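\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\FS}{\mathfrak S}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\RO}{\mathrm O}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title{Minimal Arthur Parameters and Branching Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70, 22E55; Secondary 11F67, 22E50}
\keywords{Bessel periods, non-generic Arthur parameters, Poincar\'e series, branching problem}

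\begin{abstract}
Let $\sigma$ be a cuspidal representation of a special orthogonal group, with an arbitrary global Arthur parameter $\boxplus_i(\tau_i,b_i)$. We prove that every relevant larger group has infinitely many cuspidal representations with a non-zero Bessel period against $\sigma$ and with parameter $\boxplus_i(\tau_i,b_i-1)\boxplus\phi$, where $\phi$ is generic. No parameter closer to a generic one can occur. In particular, the condition on $\sigma$ in the structure theorem of Jiang and Zhang is also sufficient.
\end{abstract}

\maketitle

\section{Introduction}

A Bessel period detects whether a cuspidal representation $\sigma$ of a special orthogonal group $\SO(W)$ occurs in a Fourier coefficient of a cuspidal representation $\pi$ of a larger group $\SO(V)$. The {\sl branching problem} fixes $\pi$ and looks for $\sigma$. The {\sl reciprocal branching problem} fixes $\sigma$ and looks for $\pi$. Jiang and Zhang \cite{JZ} studied both through the global Arthur parameters $\psi_\pi$ and $\psi_\sigma$. For a parameter
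\begin{equation}\label{psi}
\psi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_r,b_r),
\end{equation}
with $\tau_i$ cuspidal on $\GL_{a_i}$, put
$$
\psi^-=\mathop{\boxplus}_{b_i\ge2}(\tau_i,b_i-1),\qquad
n(\psi)=\sum_ia_i,\qquad d(\psi)=\sum_ia_i(b_i-1).
$$
Thus $\psi$ is generic exactly when $d(\psi)=0$.

Their structure theorem \cite[Theorem 3.1]{JZ} assumes that $\psi_\pi$ is generic and that the period is non-zero. It concludes that all $b_i\le2$ in $\psi_\sigma$, and that $\psi_\sigma^-$ is part of $\psi_\pi$. The same holds with $\pi$ and $\sigma$ exchanged \cite[Theorem 3.3]{JZ}. These are necessary conditions. Their existence theorem \cite[Theorem 6.1]{JZ} assumes that $\psi_\sigma$ is generic and that a central $L$-value is non-zero. It does not prescribe $V$, and the parameter of $\pi$ is left as a question in \cite[Section 6.2]{JZ}.

The closest related results are the following.
\begin{enumerate}
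\item Jiang, Liu and Xu \cite{JLX} construct $\pi$ with a generic parameter, under some assumptions, when $\dim W=3$ and $\psi_\sigma$ is generic.
\item Gan, Gross and Prasad \cite[Conjecture 9.1]{GGP20} predict which pairs of non-generic parameters support a period. Over $p$-adic fields, Chen, Chong and Wang \cite{CCW} prove that a relevant pair of parameters supports a Bessel model on the associated $L$-packets.
\item Haan and Kwon \cite{HK} treat the trivial representation of $\SO_3$. They prove that relevance is necessary for cuspidal $\pi$, and they construct a distinguished pair on the quasi-split groups for each relevant parameter.
\item The operation $b\mapsto b-1$ on $\mathrm{SL}_2$-types appears in the work of Clozel \cite{Cl}, Venkatesh \cite{Ve} and Hendrickson on restrictions of local unitary representations; see the introduction of \cite{GGP20}.
\end{enumerate}
None of these results solves the following problem.

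\begin{prob}[Sharp Reciprocal Branching Problem]\label{prob}
Let $\sigma$ be cuspidal on $\SO(W)$, with any parameter, and let $V\supset W$ be any relevant space. Is there a cuspidal $\pi$ on $\SO(V)$ having a non-zero Bessel period with $\sigma$? If so, what is the least value of $d(\psi_\pi)$, and what form does $\psi_\pi$ take there?
\end{prob}

We solve this problem. Such a $\pi$ always exists, and
$$
\min_\pi\, d(\psi_\pi)=d(\psi_\sigma^-).
$$
The minimum is attained by infinitely many $\pi$, and a $\pi$ with non-zero period attains it precisely when
\begin{equation}\label{min}
\psi_\pi=\psi_\sigma^-\boxplus\phi\qquad\text{with $\phi$ generic}.
\end{equation}
The lower bound and the case of equality (Theorem \ref{thm-str}) agree with the prediction of \cite{GGP20}. The main result is the existence statement (Theorem \ref{thm-main}). In it $\phi$ can be taken simple, up to one character when $n(\psi_\sigma)$ is odd.

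It follows that $\sigma$ occurs in a cuspidal representation with a generic parameter if and only if all $b_i\le2$ (Corollary \ref{cor-iff}). It also follows that \cite[Conjecture 3.2]{JZ} fails at every value of the first occurrence index (Corollary \ref{cor-false}). For the branching problem we obtain the same existence statement in the first two Bessel modules (Theorem \ref{thm-br}). This proves the Generic Summand Conjecture in dimension at least $6$ when the first occurrence index is at most one. We do not prove that conjecture in general, and we do not treat residual $\sigma$.

We use Poincar\'e series, as in \cite{PSP}, and the weak approximation argument of Burger--Sarnak type in \cite{Pr}. These methods normally obtain cuspidality from a supercuspidal local component. For non-generic $\psi_\sigma$ such a component is in general unavailable (Proposition \ref{prop-low}). Instead we impose at two places conditions that no family of Eisenstein series can satisfy together. The condition at the first place also bounds $d(\psi_\pi)$. The parameter is then identified by the method of poles used in \cite{JZ}.

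Section \ref{sec-pre} states the two global theorems that we quote. Section \ref{sec-loc} contains the local results, and Section \ref{sec-str} the structure theorem. Sections \ref{sec-rbp} and \ref{sec-bp} treat the reciprocal branching problem and the branching problem.

\section{Bessel Periods and Global Zeta Integrals}\label{sec-pre}

Let $k$ be a number field with adele ring $\BA$, and write $[G]=G(k)\backslash G(\BA)$. Let $\BH$ be the hyperbolic plane. Global quadratic spaces called $V$ or $W$ have dimension at least $2$ and are not isomorphic to $\BH$.

\subsection{Discrete spectrum}
A discrete, or cuspidal, representation is an irreducible subspace of the discrete, or cuspidal, spectrum. We use the endoscopic classification only in the following weak form. As in \cite{JZ}, we take Arthur's work as given.

\begin{thm}[Classification \cite{A,I,CZ}]\label{thm-cl}
A discrete representation $\pi$ of $\SO(V)(\BA)$ has a unique parameter $\psi_\pi$ of the form \eqref{psi} that gives its Satake parameters at almost all places. Its dimension $\sum a_ib_i$ is $2\lfloor\dim V/2\rfloor$. The pairs $(\tau_i,b_i)$ are distinct, each $\tau_i$ is self-dual, and $\tau_i$ is of orthogonal type exactly when $b_i\not\equiv\dim V \pmod 2$.
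\end{thm}

We identify $(\tau,b)$ with $\tau|\cdot|^{(1-b)/2}+\cdots+\tau|\cdot|^{(b-1)/2}$ in the free abelian group on the cuspidal representations of general linear groups, and we put $(\tau,0)=0$. An element of this group is determined by almost all its local components \cite{JS}. The operation $\psi\mapsto\psi^-$ is additive. At a finite place $v$, we write $\psi_v$ for the cuspidal support of the local component of $\psi$. It is a formal sum of supercuspidal representations, and such sums are ordered coefficientwise.

\subsection{Bessel periods}
The pair $(V,W)$ is {\sl relevant} if, possibly after exchanging the two spaces,
\begin{equation}\label{rel}
V=W\perp kw\perp\BH^\ell
\end{equation}
with $w$ anisotropic. Let $e_{\pm1},\dots,e_{\pm\ell}$ be a standard basis of $\BH^\ell$. Let $U$ be the unipotent radical of the stabilizer of the full flag defined by $e_1,\dots,e_\ell$. For a non-trivial character $\mathbf e$ of $k\backslash\BA$, put
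$$
\xi(u)=\mathbf e\Big(\sum_{i<\ell}\langle ue_{i+1},e_{-i}\rangle+\langle uw,e_{-\ell}\rangle\Big),\qquad u\in U(\BA).
$$
If $\ell=0$, then $U$ is trivial. The Bessel coefficient and the Bessel period are
$$
\CF^{\ell,w}(\Phi)(g)=\int_{[U]}\Phi(ug)\overline{\xi(u)}\,du,\qquad
\CB(\Phi,\varphi)=\int_{[\SO(W)]}\CF^{\ell,w}(\Phi)(h)\overline{\varphi(h)}\,dh.
$$
The period converges when one of the two automorphic forms is cuspidal. The {\sl first occurrence index} of a cuspidal representation is the largest $\ell$ for which some $\CF^{\ell,w}$ is non-zero on it.

\subsection{Global zeta integrals}
The next theorem is proved in \cite[Section 4 and Proposition 5.5]{JZ20}. See also \cite[Theorem 2.2 and Section 3]{JZ}, where it is used for both orders of $V$ and $W$.

\begin{thm}[Basic Identity]\label{thm-bi}
Let $(V,W)$ be relevant, in either order. Let $\pi$ on $\SO(V)$ and $\sigma$ on $\SO(W)$ be cuspidal with a non-zero Bessel period. Let $\tau$ be an isobaric sum of distinct unitary cuspidal representations, of total dimension $a$, with $\dim W+2a>\dim V$. Let $s_0\in\BC$. There are $\varphi_\pi\in\pi$ and an Eisenstein series $E(s)$ on $\SO(W\perp\BH^a)$, induced from $\tau|\det|^s\otimes\sigma$, such that
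\begin{equation}\label{bi}
\CB(E(s),\varphi_\pi)=Z_S(s)\,
\frac{L^S(s+\frac12,\tau\times\psi_\pi)}{L^S(s+1,\tau\times\psi_\sigma)\,L^S(2s+1,\tau,\varrho)},
\end{equation}
with $Z_S$ holomorphic and non-zero at $s_0$. Here $\varrho$ is $\wedge^2$ if $\dim W$ is even and $\mathrm{Sym}^2$ if it is odd.
\end{thm}

In the inducing data, $\sigma$ may have to be replaced by an outer or complex conjugate. This changes no parameter.

\section{Local Bessel Models of Unramified Representations}\label{sec-loc}

Let $F$ be a $p$-adic field with $p$ odd, and put $\nu=|\cdot|_F$. The exponent $e(\chi)$ of a character is defined by $|\chi|=\nu^{e(\chi)}$. Fix $\delta\in F^\times$. In this section $V$ and $W$ belong one to each of the Witt towers $\{\BH^i\}$ and $\{\langle\delta\rangle\perp\BH^i\}$, with $i\ge0$. Any such pair is relevant. We work with full orthogonal groups, and we write $\times$ and $\rtimes$ for normalized parabolic induction.

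Let $\pi$ and $\sigma$ be smooth representations of finite length of $\RO(V)$ and $\RO(W)$. If $\dim V>\dim W$, we write $\pi\sim\sigma$, and also $\sigma\sim\pi$, when
$$
\Hom_{\RO(W)\ltimes U}(\pi\otimes\sigma,\xi)\ne0.
$$
Equivalently, $\Hom(I_V(\sigma),\pi^\vee)\ne0$, where $I_V(\sigma)$ is the compact induction of $\sigma\otimes\xi^{-1}$ to $\RO(V)$. By Witt's theorem and conjugation by the diagonal torus, the relation is independent of the choices. It is preserved by twisting both sides by $\det$. If it holds, then it holds for some pair of irreducible constituents.

An irreducible $\pi$ is a quotient of some $\kappa_1\times\cdots\times\kappa_t\rtimes\rho$. Here the $\kappa_i$ are supercuspidal representations of general linear groups, and $\rho$ is supercuspidal on $\RO(V_0)$ with $V_0\not\cong\BH$. Put
$$
\supp\pi=\sum_i(\kappa_i+\kappa_i^\vee).
$$
We say that $\pi$ is of {\sl linear type} if $\dim V_0\le1$. Otherwise $\dim V_0\ge3$. A supercuspidal $\kappa$ is {\sl foreign} to $\pi$ if no unramified twist of $\kappa$ occurs in the support of a constituent of $\pi$. We apply all these notions to representations of special orthogonal groups by inducing them to the full groups.

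\subsection{Parabolic induction}
The first lemma is the Mackey calculation of \cite[Section 15]{GGP12} and \cite[Section 1]{MW12}. Write $W=W_{(i)}\perp\BH^i$, and let $\tau^{(i)}$ be the Bernstein--Zelevinsky derivative \cite{BZ}.

\begin{lem}\label{lem-mackey}
Let $V=W\perp Fw=V_0\perp\BH^a$ with $a\ge1$. Let $\tau$ and $\pi_0$ be representations of $\GL_a(F)$ and $\RO(V_0)$. The restriction of $\tau\rtimes\pi_0$ to $\RO(W)$ has a filtration whose graded pieces, from top to bottom, are
$$
\Pi_0=\nu^{1/2}\tau\rtimes\pi_0|_{\RO(W_{(a)})},\qquad
\Pi_i=\nu^{1/2}\tau^{(i)}\rtimes I_{W_{(a-i)}}(\pi_0)\quad(1\le i\le a).
$$
The piece $\Pi_0$ is absent if $W_{(a)}$ does not exist.
\end{lem}

\begin{proof}
The group $\RO(W)$ has at most two orbits on the isotropic $a$-dimensional subspaces $X$ of $V$. The closed orbit, where $X\subset W$, gives $\Pi_0$; the twist comes from the two modulus characters. On the open orbit write $X=Y\oplus F(w+x)$, with $Y=X\cap W$ and $x\in W$. The stabilizer of $X$ consists of the elements that preserve $Y$ and fix $x$ modulo $Y$. It acts on $X$ through the mirabolic subgroup, and on $X^\perp/X$ through $\RO(V_0)$. The Bernstein--Zelevinsky filtration of $\tau$ and induction in stages give the other pieces.
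\end{proof}

For a character $\chi$, let $r_\chi\sigma$ be the largest quotient of the normalized Jacquet module of $\sigma$ along $\GL_1\times\RO(W_{(1)})$ on which $\GL_1$ acts by $\chi$. It is zero if $W$ is anisotropic. Put $\chi^*=\chi^{-1}\nu^{-1/2}$, so that $\chi^{**}=\chi$. The device of adding auxiliary supercuspidal factors in the next proof comes from \cite{GGP12,MW12,Ch}.

\begin{lem}\label{lem-ind}
The following hold in all dimensions.
\begin{enumerate}
\item If $\kappa$ is foreign to $\sigma$, then $\kappa\rtimes\pi\sim\sigma$ if and only if $\pi\sim\sigma$.
\item If $\pi\sim r_{\chi^*}\sigma$, then $\chi\rtimes\pi\sim\sigma$. If $\chi\rtimes\pi\sim\sigma$, then $\pi\sim r_{\chi^*}\sigma$ or $\pi\sim\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\sigma$ live on $W$. Let $\tau$ be a product of supercuspidal representations foreign to $\sigma$, such that $\tau\rtimes\pi$ lives in dimension $\dim W+1$. In Lemma \ref{lem-mackey} the bottom piece is $I_W(\pi)$, and the other pieces lie in Bernstein components that do not meet $\sigma^\vee$. Hence $\tau\rtimes\pi\sim\sigma$ if and only if $\pi\sim\sigma$. By multiplying $\kappa$ with foreign characters, we deduce (1) whenever $\kappa\rtimes\pi$ lives in dimension at most $\dim W+1$.

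In general, choose characters $\theta_i,\theta'_j$ for $i,j\ge1$, with pairwise distinct and sufficiently large conductors. Put $\pi_i=\theta_i\times\cdots\times\theta_1\rtimes\pi$ and $\sigma_j=\theta'_j\times\cdots\times\theta'_1\rtimes\sigma$. By the case just proved, the truth of $\pi_i\sim\sigma_j$ is unchanged when we increase the index on the smaller space. Any two pairs $(i,j)$ lead to a common pair by such moves, so the truth is independent of $(i,j)$. The same applies to $\kappa\rtimes\pi$ in place of $\pi$. For large $j$ we get
$$
\kappa\rtimes\pi\sim\sigma\iff\kappa\rtimes\pi\sim\sigma_j\iff\pi\sim\sigma_j\iff\pi\sim\sigma.
$$

(2) For $\theta$ of large conductor we have $\theta\times\chi\cong\chi\times\theta$ and, by the geometric lemma, $r_{\chi^*}(\theta\rtimes\sigma)=\theta\rtimes r_{\chi^*}\sigma$. By (1) we may therefore assume that $\chi\rtimes\pi$ lives in dimension $\dim W+1$. Apply Lemma \ref{lem-mackey} with $a=1$. By Frobenius reciprocity, $\Hom(\Pi_0,\sigma^\vee)\ne0$ means $\pi\sim r_{\chi^*}\sigma$, and $\Hom(\Pi_1,\sigma^\vee)\ne0$ means $\pi\sim\sigma$.
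\end{proof}

\subsection{A lower bound for the support}
A segment is a sum $\Delta=[x,y]=\nu^x+\nu^{x+1}+\cdots+\nu^y$ with $x\in\BC$. We also regard it as the character $|\det|^{(x+y)/2}$ of $\GL_{y-x+1}(F)$. Put $\Delta^-=[x+\frac12,y-\frac12]$. Let $\chi[b]$ be the segment of length $b$ centred at an unramified character $\chi$. Consider a sum
\begin{equation}\label{N}
N=\sum_{i=1}^n\chi_i[b_i],\qquad |e(\chi_i)|<\tfrac12,\qquad \sum_i b_i=2\lfloor\dim W/2\rfloor.
\end{equation}
We assume that, apart from some terms $\one[b]$ with $b\not\equiv\dim W\pmod 2$, its terms are grouped in pairs $\chi[b]+\chi^{-1}[b]$. Put $N^-=\sum\chi_i[b_i-1]$, and let $\epsilon\in\{0,1\}$ be the parity of $n$. Note that $\epsilon=1$ forces $\dim W$ to be odd. Let $\sigma_N$ be the irreducible representation of $\RO(W)$ with support $N$ that has a vector fixed by the standard maximal compact subgroup.

\begin{prop}[Lower Bound]\label{prop-low}
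Let $\pi$ be irreducible, and suppose that $\pi\sim\theta_1\times\cdots\times\theta_h\rtimes\sigma_N$, where $h\ge0$ and the $\theta_i$ are unramified characters. Then $\supp\pi\ge N^--\epsilon\one\ge0$. If $\pi$ is of linear type, then $\supp\pi\ge N^-+\epsilon\one$.
\end{prop}

\begin{proof}
For $b\equiv b'\pmod2$ and $\Delta=[\frac{1-b'}2,\frac{b-1}2]$ we have
$$
\Delta+\Delta^\vee=\one[b]+\one[b'],\qquad \Delta^-+(\Delta^-)^\vee=\one[b-1]+\one[b'-1].
$$
So we can write
$$
N=\sum_i(\Delta_i+\Delta_i^\vee)+\one[c],\qquad
N^-=\sum_i\big(\Delta_i^-+(\Delta_i^-)^\vee\big)+\epsilon\,\one[c-1],
$$
where $c=0$ if $\epsilon=0$, and $c$ is even and positive if $\epsilon=1$. Add the $\theta_i$ to the list of the $\Delta_i$, as segments of length one. Then $\sigma=\theta_1\times\cdots\times\theta_h\rtimes\sigma_N$ is a subquotient of $\Delta_1\times\cdots\times\Delta_r\rtimes\one_c$, where $\one_c$ is the trivial representation of the group of Witt index $c/2$.

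Write $\pi$ as a quotient of $\kappa_1\times\cdots\times\kappa_t\rtimes\rho$, and remove the $\kappa_i$ one at a time by Lemma \ref{lem-ind}. We find a constituent $\mu_1\otimes\cdots\otimes\mu_j\otimes\sigma_0$ of a Jacquet module of $\sigma$ such that $\rho\sim\sigma_0$ and $\mu_1^*,\dots,\mu_j^*$ is a subsequence of the $\kappa_i$. Thus
\begin{equation}\label{mu}
\supp\pi\ge\sum_{i=1}^j\big(\mu_i\nu^{1/2}+\mu_i^{-1}\nu^{-1/2}\big).
\end{equation}
The geometric lemma \cite{BZ,Ta} describes this constituent. Each $\Delta_i$ is cut into consecutive, possibly empty, segments $L_i,\Delta_i',R_i$, in increasing order. There is an even $c'\le c$ such that $\sigma_0$ is a constituent of $\Delta_1'\times\cdots\times\Delta_r'\rtimes\one_{c'}$ and
$$
\mu_1+\cdots+\mu_j=\sum_i(L_i+R_i^\vee)+[\tfrac{1-c}2,\tfrac{-1-c'}2].
$$

We claim that each $\Delta_i'$ has length at most one. Suppose that some $\Delta'=\Delta_i'$ is longer. Add ramified characters to $\rho$ or to $\sigma_0$ until the space of $\sigma_0$ is larger by exactly one. By Lemma \ref{lem-ind}(1), the restriction of some $\Delta'\rtimes\sigma_1$ to a hyperplane then has an irreducible subquotient whose support contains no unramified character. But in Lemma \ref{lem-mackey} only $\Pi_0$ and $\Pi_1$ survive for $\tau=\Delta'$. Both are induced from an unramified character of a non-trivial general linear group, which is a contradiction.

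Let $\Delta_i=[x,y]$. If $\Delta_i'=\nu^z$, then
$$
L_i\nu^{1/2}+R_i\nu^{-1/2}=[x+\tfrac12,z-\tfrac12]+[z+\tfrac12,y-\tfrac12]=\Delta_i^-.
$$
If $\Delta_i'$ is empty, the left side contains $\Delta_i^-$. So $\Delta_i$ contributes at least $\Delta_i^-+(\Delta_i^-)^\vee$ to \eqref{mu}. This settles the case $\epsilon=0$.

Let $\epsilon=1$. If $\pi$ is of linear type, then $\rho$ lives on the zero space, and $\rho\sim\sigma_0$ says that $\sigma_0$ is generic. By the heredity of Whittaker models, $c'=0$. The segment $[\frac{1-c}2,-\frac12]$ then contributes $\one[c-1]+\one$ to \eqref{mu}, as required. For general $\pi$, write $\one[c]=\Delta+\Delta^\vee$ with $\Delta=[\frac12,\frac{c-1}2]$, and repeat the argument with this extra segment in place of $\one_c$. It contributes $\one[c-1]-\one$.
\end{proof}

\subsection{Existence of local models}

\begin{prop}[Local Existence]\label{prop-ex}
Let $\delta$ be a unit, let $\dim W\ge2$, and put $2j=\dim N^-+\epsilon$.
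\begin{enumerate}
\item If $V$ has Witt index $j$, some constituent $\pi^0$ of an unramified principal series of $\RO(V)$ satisfies $\pi^0\sim\sigma_N$.
\item If $\dim V>\dim W$, some irreducible representation $\pi$ of $\RO(V)$, not of linear type, satisfies $\pi\sim\sigma_N$.
\item The conclusion of {\rm(2)} also holds if $\dim V\ge2j+3$, provided that we may replace $\delta$ by another element of $F^\times$ when $\dim W$ is even.
\end{enumerate}
\end{prop}

\begin{proof}
By the Langlands classification, a spherical representation embeds in the principal series whose exponents are non-positive and increasing. Let $\beta$ be the sum of the unitary $\chi_i$ in \eqref{N} with $b_i$ even. The characters of exponent $\pm\frac12$ in $N$ are those of $\beta[2]$. Every other term of \eqref{N} contains exactly one character with $|e|<\frac12$. Therefore
$$
\sigma_N\hookrightarrow\mu'\times\beta\nu^{-1/2}\times\alpha\rtimes\one
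\cong\mu'\times\alpha\times\beta\nu^{-1/2}\rtimes\one.
$$
Here $\mu'$ is a product of characters of exponent less than $-\frac12$, and $\alpha$ is a product of $(n-\dim\beta)/2$ characters with exponents in $(-\frac12,0]$. The spherical vector lies in $\mu'\times\alpha\rtimes\sigma_{\beta[2]}$, and hence so does $\sigma_N$.

Write $\beta=\sum_{i=1}^t(\beta_i+\beta_i^{-1})+\epsilon\one$. Then $\sigma_{\beta[2]}$ is a constituent, hence a direct summand, of the unitary representation $\beta_1[2]\times\cdots\times\beta_t[2]\rtimes\one_{2\epsilon}$. Since $\one_2\hookrightarrow\nu^{-1/2}\rtimes\one$, we obtain
$$
\sigma_N\hookrightarrow\mu'\times\Lambda\rtimes\one,\qquad
\Lambda=\alpha\times\beta_1[2]\times\cdots\times\beta_t[2]\times\nu^{-1/2},
$$
with the last factor omitted if $\epsilon=0$. No two segments in $\Lambda$ are linked, so $\Lambda$ is irreducible \cite{Z}. It therefore embeds in the principal series attached to any shuffle of its segments. Take a shuffle that ends with the $\beta_i\nu^{1/2}$ and $\alpha$. This gives
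$$
\sigma_N\hookrightarrow\mu_1\times\cdots\times\mu_j\rtimes I(\lambda),\qquad
I(\lambda)=\lambda_1\times\cdots\times\lambda_{\lfloor n/2\rfloor}\rtimes\one,
$$
with $-\frac12<e(\lambda_i)\le\frac12$. In particular,
\begin{equation}\label{cs}
\lambda\circ\gamma^\vee\ne\nu^{-1}\quad\text{for every positive root }\gamma.
\end{equation}
Let $\sigma_0\subset I(\lambda)$ be the image of $\sigma_N$ under evaluation at the identity. It contains the spherical vector, and it is a quotient of $r_{\mu_j}\cdots r_{\mu_1}\sigma_N$. By Lemma \ref{lem-ind}(2),
\begin{equation}\label{lift}
\rho\sim\sigma_0\quad\Longrightarrow\quad\mu_1^*\times\cdots\times\mu_j^*\rtimes\rho\sim\sigma_N.
\end{equation}

(1) By \eqref{cs} and the Casselman--Shalika formula \cite{CS}, the Jacquet integral for an unramified generic character is non-zero on the spherical vector. As $\delta$ is a unit, this says that $\rho\sim\sigma_0$ for a character $\rho$ of $\RO(V_0)$ with $\dim V_0\le1$. Apply \eqref{lift}.

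(3) Let $\rho$ be supercuspidal in dimension $3$ or $4$, and generic for the character defined by the two towers. By Lemma \ref{lem-ind}(1), $\rho\sim I(\lambda)$, after a twist of $\rho$ by $\det$ if necessary. For a split group with connected centre, \eqref{cs} implies that the spherical vector generates the principal series \cite{K}. If $\dim W$ is odd, we get $\sigma_0=I(\lambda)$.

If $\dim W$ is even, apply the same criterion to the connected similitude group. It shows that $I(\lambda)$ is a sum of conjugates of $\sigma_0$ and $\sigma_0\otimes\det$ by similitudes. One of these conjugates is related to $\rho$. Transporting back, we get a supercuspidal $\rho'\sim\sigma_0$, with $\delta$ multiplied by a similitude factor. In both cases apply \eqref{lift}, and then add ramified characters to reach $V$.

(2) The first embedding of the proof gives $\sigma_N\hookrightarrow\mu_1'\times\cdots\times\mu'_{m-1}\rtimes\sigma_1$, where $m$ is the Witt index of $W$ and $\sigma_1$ is irreducible and spherical in dimension $2$ or $3$. As in (3), it suffices to find a supercuspidal $\rho\sim\sigma_1$ in dimension $3$ or $4$. If the principal series containing $\sigma_1$ is $\sigma_1$ or $\sigma_1\oplus(\sigma_1\otimes\det)$, a generic $\rho$ works by Lemma \ref{lem-ind}(1). Otherwise $\sigma_1$ restricts to a quadratic character $\omega$ of $\SO_3=\PGL_2$. Take a supercuspidal representation $\rho_1$ of $\PGL_2(F)$, pull back $\rho_1\boxtimes\rho_1^\vee\omega$ along $\SO_4\to\PGL_2\times\PGL_2$, and induce to $\RO_4$. Since $\SO_3$ maps to the diagonal, some constituent is related to $\sigma_1$.
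\end{proof}

\section{Bessel Periods and Minimal Arthur Parameters}\label{sec-str}

Given finitely many quadratic spaces and discrete representations, call a finite odd place $v$ {\sl good} if the following hold at $v$.
\begin{itemize}
\item The spaces are split and unimodular.
\item The representations are spherical, with Satake parameters given by their Arthur parameters.
\item All the $\tau_i$ in these parameters are unramified with trivial central character.
\end{itemize}
Almost all places that split in a suitable multiquadratic extension are good, so there are infinitely many good places.

At a good place, $\tau_{i,v}$ is a self-dual sum of unramified characters with $|e|<\frac12$ \cite{JS} and with trivial product. These characters pair off as $\chi+\chi^{-1}$, except for one copy of $\one$ when $a_i$ is odd. In that case $\tau_i$ is orthogonal. Hence $N=\psi_{\sigma,v}$ is a sum as in \eqref{N}, with $n=n(\psi_\sigma)$. A non-zero period of $\pi$ and $\sigma$ gives $\pi_v\sim\sigma_N$.

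For a sum $X$ of characters, let $o(X)$ be the number of its terms with exponent outside $(-\frac12,\frac12]$. Each segment in \eqref{N} has exactly one term inside this interval. So at a good place
\begin{equation}\label{o}
o(\psi_v)=d(\psi).
\end{equation}

In the rest of this section $(V,W)$ is relevant, in either order. We assume that $\pi$ on $\SO(V)$ and $\sigma$ on $\SO(W)$ are cuspidal with a non-zero Bessel period. Put
$$
Q=\psi_\pi-\psi_\sigma^-.
$$
It is a combination of pairs $(\tau,b)$ with coefficients $\pm1$.

\begin{prop}[Residual Representations]\label{prop-res}
Let $c$ be the largest $b$ occurring in $Q$. Let $(\tau_1,c),\dots,(\tau_t,c)$, with $t\ge1$, be distinct terms of $Q$ with coefficient $+1$, and put $a=\sum_{i=1}^t\dim\tau_i$. There is a discrete representation $\Sigma$ of $\SO(W\perp\BH^a)$ with
\begin{equation}\label{Sigma}
\psi_\Sigma=\psi_\sigma+\sum_{i=1}^t\big((\tau_i,c+1)-(\tau_i,c-1)\big)
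\end{equation}
such that $\psi_{\pi,v}\ge\psi_{\Sigma,v}^-$ at almost all good places. If $\dim W+2a>\dim V$, then $\Sigma$ can be chosen to have a non-zero Bessel period with $\pi$.
\end{prop}

\begin{proof}
Put $s_0=c/2$. Expanding the $L$-functions gives
$$
\frac{L^S(s+\frac12,\tau_i\times\psi_\pi)}{L^S(s+1,\tau_i\times\psi_\sigma)}
=\frac{L^S(s+\frac12,\tau_i\times Q)}{\prod_{(\tau',b)\in\psi_\sigma}L^S(s+\frac{b+1}2,\tau_i\times\tau')}.
$$
At $s_0$, every Rankin--Selberg factor on the right is evaluated at a real point $\ge1$. The point $1$ arises only from the terms $(\tau',c)$ of $Q$. By \cite{JS,Sh81}, the quotient has a simple pole at $s_0$.

Suppose first that $\dim W+2a>\dim V$. Take $\tau=\tau_1\boxplus\cdots\boxplus\tau_t$ in Theorem \ref{thm-bi}. The Euler product $L^S(2s_0+1,\tau,\varrho)$ converges absolutely, so \eqref{bi} has a pole of order $t$ at $s_0$.

The series $E(s)$ is the restriction to the diagonal of an Eisenstein series $E(s_1,\dots,s_t)$ induced from $\bigotimes_i\tau_i|\cdot|^{s_i}\otimes\sigma$. The singularities of the latter are those of its constant terms, which are built from rank one intertwining operators \cite[Chapter IV]{MW95}. Consider them near $(s_0,\dots,s_0)$. The operators in the variables $s_i\pm s_j$ are holomorphic, because the $\tau_i$ are distinct and self-dual \cite{MW89}. The operator in the variable $s_i$ has at most a simple pole. Hence $\prod_i(s_i-s_0)E(s_1,\dots,s_t)$ is holomorphic there.

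Let $\CE$ be the space of its values at $(s_0,\dots,s_0)$. Only Weyl elements that change all $t$ signs contribute to the cuspidal constant terms of $\CE$. So the exponents are $(-s_0,\dots,-s_0)$, and $\CE$ is square-integrable by Langlands' criterion. The pole of order $t$ shows that some irreducible summand $\Sigma$ of $\CE$ has a non-zero period with $\pi$. Its Satake parameters give \eqref{Sigma}.

If $\dim W+2a<\dim V$, add to $\tau$ a summand $\tau_0=\tau'|\cdot|^{iy}$, with $\tau'$ unitary cuspidal of large dimension. For all real $y$ outside a countable set, \eqref{bi} still has a pole of order $t$, and no singular hyperplane involving the new variable passes through our point. By induction in stages and analytic continuation in the new variable, the leading coefficient of $E(s)$ is an Eisenstein series induced from $\tau_0|\cdot|^{s_0}\otimes\CE$. Hence some summand $\Sigma$ of $\CE$ satisfies $\pi_v\sim\tau_{0,v}\nu^{s_0}\rtimes\Sigma_v$ at almost all good places.

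In both cases Proposition \ref{prop-low} gives $\psi_{\pi,v}\ge\psi_{\Sigma,v}^-$.
\end{proof}

\begin{thm}[Structure of $\psi_\pi$]\label{thm-str}
We have $d(\psi_\pi)\ge d(\psi_\sigma^-)$. Equality holds if and only if $\psi_\pi=\psi_\sigma^-\boxplus\phi$ with $\phi$ generic, possibly empty.
\end{thm}

When $\psi_\pi$ is generic, equality is forced, and we recover Theorems 3.1 and 3.3 of \cite{JZ}.

\begin{proof}
Let $v$ be good. Proposition \ref{prop-low} gives $Q_v\ge0$. By \eqref{o},
$$
d(\psi_\pi)-d(\psi_\sigma^-)=o(Q_v)\ge0.
$$
Equality clearly holds under \eqref{min}. Conversely, assume equality and $Q\ne0$. Let $c$ be the largest $b$ occurring in $Q$.

Some $(\tau,c)$ has coefficient $+1$. Indeed, $(\tau,c)_v$ contains a character of exponent at least $\frac{c-1}2$, while the terms with $b<c$ have only smaller exponents. If all terms with $b=c$ were negative, $Q_v\ge0$ would fail. Apply Proposition \ref{prop-res} to all the positive terms $(\tau_i,c)$. At almost all good places,
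$$
Q_v\ge\psi_{\Sigma,v}^--\psi_{\sigma,v}^-.
$$
If $c\ge2$, the right side is $\sum_i(\tau_{i,v}\nu^{(c-1)/2}+\tau_{i,v}\nu^{(1-c)/2})$. It contains a character of exponent at most $-\frac12$, which contradicts $o(Q_v)=0$. So $c=1$, and the right side is $\sum_i\tau_{i,v}$. Then $\dim Q$ is at least the dimension of the positive part of $Q$, and $Q$ has no negative term.
\end{proof}

\section{Reciprocal Branching Problem}\label{sec-rbp}

\subsection{The parameter at a ramified place}
Theorem \ref{thm-cl} says nothing about a given ramified place. We recover what we need by the standard comparison of Plancherel measures; compare \cite{Sh90} and \cite[Appendix B]{GI}.

\begin{lem}\label{lem-lg}
Let $\pi$ be cuspidal on $\SO(V)$. Let $v$ be a finite odd place at which $V$ is split and $\pi_v$ is of linear type. Then $\psi_{\pi,v}=\supp\pi_v$.
\end{lem}

\begin{proof}
Let $S$ be a finite set containing $v$ and the archimedean places, outside which $\pi$ is unramified and matches $\psi_\pi$. Let $\kappa$ be supercuspidal on $\GL_m(k_v)$. By \cite[Appendice 1]{He}, there is a cuspidal $\tau$ on $\GL_m$ with prescribed supercuspidal components, up to unramified twist, at the finite places of $S$. Take $\tau_v$ to be a twist of $\kappa$. At the other finite $u\in S$, take $\tau_u$ with a very ramified central character. Then no unramified twist of $\tau_u$ is $\tau_u^\vee$, or occurs in $\psi_{\pi,u}$ or in the support of $\pi_u$.

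For a self-dual local parameter $X$ at a place $u$, put
$$
\Gamma_u(s,X)=\gamma(s,\tau_u\times X)\gamma(-s,\tau_u^\vee\times X)\gamma(2s,\tau_u,\varrho)\gamma(-2s,\tau_u^\vee,\varrho),
$$
with $\varrho$ attached to $V$ as in Theorem \ref{thm-bi}. Let $\mu_u(s)$ be the Plancherel measure of $\tau_u\nu^s\otimes\pi_u$. Below, $\doteq$ means that two functions have the same zeros and poles. The functional equations of the global intertwining operator and of the $L$-functions give
$$
\prod_{u\in S'}\mu_u(s)\doteq\prod_{u\in S'}\Gamma_u(s,\psi_{\pi,u})
$$
for every large finite set $S'\supset S$.

By Shahidi's formula \cite[Corollary 3.6]{Sh90} and multiplicativity, the factors at $u\notin S$ agree, and $\mu_v(s)\doteq\Gamma_v(s,\supp\pi_v)$. At the other finite places of $S$, neither factor has a zero or a pole, by the choice of $\tau_u$. For $\mu_u$ this follows from multiplicativity and Harish-Chandra's theory in corank one \cite{Wa}. The archimedean factors have their zeros and poles on finitely many horizontal lines, whereas the factors at $v$ have an imaginary period. Hence
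$$
\Gamma_v(s,\supp\pi_v)\doteq\Gamma_v(s,\psi_{\pi,v}).
$$
Let $f(x)$ be the coefficient of $\tau_v^\vee\nu^x$ in $\supp\pi_v-\psi_{\pi,v}$. Comparing orders at $s=-x$ gives $2f(x)=f(x-1)+f(x+1)$. Since $f(x)=0$ when $|\mathrm{Re}\,x|$ is large, $f=0$. As $\kappa$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Conditions at two places}
Let $(V,W)$ be relevant in either order, with $\dim V\ge3$. Let $\sigma$ be cuspidal on $\SO(W)$ with parameter $\psi$, and let $\epsilon$ be the parity of $n(\psi)$. Define an integer $a$ by
\begin{equation}\label{a}
2\lfloor\dim V/2\rfloor=\dim\psi^-+\epsilon+2a,
\end{equation}
and assume that $a\ge1$. Let $v_1\ne v_2$ be places that are good for $\sigma$ and at which $V$ is split. Let $\kappa$ be a supercuspidal representation of $\GL_a(k_{v_1})$ whose central character has ramified square. We define two unions of Bernstein components.
\begin{itemize}
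\item $\FS_1$ consists of the irreducible representations of $\SO(V)(k_{v_1})$ of linear type whose support is $\kappa\nu^x+\kappa^\vee\nu^{-x}$, for some $x$, plus a sum of unramified characters.
\item $\FS_2$ consists of the irreducible representations of $\SO(V)(k_{v_2})$ that are not of linear type.
\end{itemize}
Both are stable under contragredients and under conjugation by $\RO(V)$.

\begin{prop}[Cuspidality and Minimality]\label{prop-crit}
Let $P$ be a smooth rapidly decreasing function on $[\SO(V)]$ with the following properties.
\begin{enumerate}
\item[(i)] For $i=1,2$, the representation of $\SO(V)(k_{v_i})$ generated by $P$ lies in $\FS_i$.
\item[(ii)] If an automorphic form is not orthogonal to $P$, then the representation it generates has a non-zero Bessel period with $\sigma$.
\end{enumerate}
Then $P$ is cuspidal. Every cuspidal $\pi$ not orthogonal to $P$ has parameter $\psi^-\boxplus\phi$, where $\phi$ is generic and $\phi_{v_1}=\kappa\nu^x+\kappa^\vee\nu^{-x}+\epsilon\one$ for some $x$.
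\end{prop}

\begin{proof}
By Proposition \ref{prop-low} and \eqref{a}, a member of $\FS_1$ that is related to $\sigma_{v_1}$ has support
\begin{equation}\label{rigid}
\kappa\nu^x+\kappa^\vee\nu^{-x}+\psi_{v_1}^-+\epsilon\one.
\end{equation}

Suppose that $P$ is not cuspidal. Then it is not orthogonal to some pseudo-Eisenstein series with proper cuspidal data \cite[Chapter II]{MW95}. Hence $\langle E(\underline s),P\rangle$ is not identically zero in the domain of convergence, for some Eisenstein series induced from cuspidal data
$$
\tau_1'|\cdot|^{s_1}\otimes\cdots\otimes\tau_t'|\cdot|^{s_t}\otimes\pi',\qquad t\ge1.
$$
Let $X_v$ be the sum of the cuspidal supports of the $\tau'_{i,v}\nu^{s_i}$ and of their contragredients. Its dimension is independent of $v$. Choose $\underline s$ so that the pairing is non-zero and, for $v=v_1,v_2$, no term of $X_v$ occurs in $\psi_v^-+\one$. The second condition excludes only countably many hyperplanes.

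By (i) and (ii), the induced representation at $v_i$ lies in $\FS_i$ and is related to $\sigma_{v_i}$. At $v_1$, formula \eqref{rigid} forces $X_{v_1}=\kappa\nu^x+\kappa^\vee\nu^{-x}$. So $\dim X_{v_2}=2a$. At $v_2$, Proposition \ref{prop-low} shows that the support contains $X_{v_2}+\psi_{v_2}^--\epsilon\one$. The dimension of this sum is $2\lfloor\dim V/2\rfloor-2\epsilon$. It is at least $\dim V-2$, because $\epsilon=1$ forces $\dim V$ to be even. But the support of a member of $\FS_2$ has dimension at most $\dim V-3$. This contradiction shows that $P$ is cuspidal.

Now let $\pi$ be cuspidal and not orthogonal to $P$. It has a non-zero period with $\sigma$, and $\pi_{v_1}\in\FS_1$. By Lemma \ref{lem-lg}, $\psi_{\pi,v_1}$ is given by \eqref{rigid}. On the other hand, $\psi_{\pi,v_1}$ is a sum of strings
$$
\kappa'\nu^{(1-b)/2}+\cdots+\kappa'\nu^{(b-1)/2},
$$
one for each $(\tau,b)$ in $\psi_\pi$ and each $\kappa'$ in the cuspidal support of $\tau_{v_1}$. The dimensions of these $\kappa'$ add up to $n(\psi_\pi)$. The terms $\kappa\nu^x$ and $\kappa^\vee\nu^{-x}$ lie on different strings. So do the $n(\psi^-)+\epsilon$ unramified characters in \eqref{rigid} with exponent in $(-\frac12,\frac12]$. Hence
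$$
n(\psi_\pi)\ge2a+n(\psi^-)+\epsilon.
$$
By \eqref{a} this says that $d(\psi_\pi)\le d(\psi^-)$. Theorem \ref{thm-str} and \eqref{rigid} finish the proof.
\end{proof}

\subsection{Poincar\'e series}

\begin{thm}[Sharp Reciprocal Branching]\label{thm-main}
Let $\sigma$ be a cuspidal representation of $\SO(W)(\BA)$ with an arbitrary parameter $\psi$. Let $V=W\perp kw\perp\BH^\ell$, with any $\langle w,w\rangle\in k^\times$ and any $\ell\ge0$. There are infinitely many cuspidal representations $\pi$ of $\SO(V)(\BA)$, with distinct parameters, that have a non-zero Bessel period with $\sigma$ and satisfy
$$
\psi_\pi=\psi^-\boxplus\phi,\qquad\phi\text{ generic}.
$$
They can be chosen so that $\phi=(\eta,1)$ is simple if $n(\psi)$ is even, and so that $\phi$ is $(\eta,1)$ or $(\eta,1)\boxplus(\chi,1)$, with $\chi$ a character, if $n(\psi)$ is odd.
\end{thm}

\begin{proof}
Here $a\ge1$ in \eqref{a}. Indeed, $n(\psi)\ge2$ if $\dim W$ is even, and $\dim V\ge\dim\psi+2$ if it is odd. Choose $v_1,v_2$ good for $V$, $W$ and $\sigma$, and choose $\kappa$ as above. By Proposition \ref{prop-ex}(1) and Lemma \ref{lem-ind}(1), we have $\kappa\rtimes\pi^0\sim\sigma_{v_1}$. Together with Proposition \ref{prop-ex}(2), this shows that for $i=1,2$ some member of $\FS_i$ is related to $\sigma_{v_i}$.

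Put $G=\SO(V)$ and $R=\SO(W)\ltimes U$. Take $\varphi=\otimes\varphi_v\in\sigma$, and extend it to $R(\BA)$ by $\varphi(uh)=\xi(u)\varphi(h)$. For $f=\otimes f_v\in C_c^\infty(G(\BA))$ put
$$
P(g)=\int_{[R]}\sum_{\gamma\in G(k)}f(r^{-1}\gamma g)\,\varphi(r)\,dr
=\sum_{\gamma\in R(k)\backslash G(k)}\int_{R(\BA)}f(r^{-1}\gamma g)\varphi(r)\,dr.
$$
The kernel $\sum_\gamma f(r^{-1}\gamma g)$ has moderate growth, and it vanishes unless $r$ and $g$ have comparable heights in $[G]$. As $\varphi$ is rapidly decreasing and $[U]$ is compact, $P$ is rapidly decreasing. For an automorphic form $\Phi$, unfolding gives $\langle\Phi,P\rangle=\CB(\Phi',\varphi)$, where $\Phi'(x)=\int\overline{f(g)}\Phi(xg)\,dg$. So $P$ satisfies (ii).

The functions
$$
F_v(g)=\int_{R(k_v)}f_v(r^{-1}g)\,(\sigma_v\otimes\xi_v)(r)\varphi_v\,dr
$$
span the compact induction of $\sigma_v\otimes\xi_v$ to $G(k_v)$ at a finite place $v$. The map $f_v\mapsto F_v$ commutes with right translations. At $v_i$ this induced representation has a non-zero part in $\FS_i$. We can therefore choose $f_{v_i}$ in the $\FS_i$-part of $C_c^\infty(G(k_{v_i}))$, and $\varphi_{v_i}$, so that $F_{v_i}(1)\ne0$. Then $P$ satisfies (i).

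At a third finite place $v_3$, let $f_{v_3}$ be the characteristic function of a small compact open subgroup $K'$. Then $F_{v_3}(1)$ is a positive multiple of $\varphi_{v_3}$. At all other places choose any data with $F_v(1)\ne0$, spherical almost everywhere. On $\SO(W)(\BA)$, the term $\gamma=1$ of $P$ is the non-zero cusp form $\otimes_vF_v(1)\in\sigma$. Choose a point $h_0$, independent of $K'$, where it does not vanish.

The group $R$ is the stabilizer of the vector
$$
x_0=(e_1,\ e_1\wedge e_2,\ \dots,\ e_1\wedge\cdots\wedge e_\ell,\ e_1\wedge\cdots\wedge e_\ell\wedge w)
$$
in the exterior algebra of $V$. If $\gamma$ contributes to $P(h_0)$, then the rational vector $\gamma^{-1}x_0$ lies in the compact adelic set $h_0(\supp f)^{-1}x_0$. There are finitely many such vectors, and for small $K'$ only $x_0$ remains. So $P(h_0)\ne0$.

Proposition \ref{prop-crit} now gives a cuspidal $\pi$ with a non-zero period and with parameter $\psi^-\boxplus\phi$. The summand $\eta$ of $\phi$ that contains $\kappa\nu^x$ at $v_1$ is self-dual, so it also contains $\kappa^\vee\nu^{-x}$. Hence $\dim\eta\ge2a=\dim\phi-\epsilon$. Varying the inertial class of $\kappa$ gives infinitely many parameters.
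\end{proof}

Theorems \ref{thm-str} and \ref{thm-main} together answer Problem \ref{prob}.

\subsection{Relations with the results of Jiang and Zhang}
The first consequence is the converse of \cite[Theorem 3.1]{JZ}.

\begin{cor}\label{cor-iff}
Let $\sigma$ be cuspidal with parameter \eqref{psi}, and let $V$ be as in \eqref{rel}. Some cuspidal representation of $\SO(V)(\BA)$ with a generic parameter has a non-zero Bessel period with $\sigma$ if and only if all $b_i\le2$.
\end{cor}

\begin{proof}
The least value of $d(\psi_\pi)$ is $d(\psi^-)$, which is zero exactly when all $b_i\le2$.
\end{proof}

The longest blocks of $\psi$ can also be lengthened instead of shortened, if $\pi$ is allowed to be residual. For generic $\psi$, this shows that every subset permitted by \cite[Theorem 3.3]{JZ} occurs in the discrete spectrum.

\begin{cor}
In the situation of Theorem \ref{thm-main}, let $I$ be a non-empty set of indices at which $b_i$ is maximal, and let $\ell\ge a_I=\sum_{i\in I}a_i$. There are infinitely many discrete representations of $\SO(V)(\BA)$ that have a non-zero Bessel period with $\sigma$ and a parameter of the form
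$$
\sum_{i\in I}(\tau_i,b_i+1)+\sum_{i\notin I}(\tau_i,b_i-1)+\phi,\qquad\phi\text{ generic}.
$$
\end{cor}

\begin{proof}
Take $\pi$ from Theorem \ref{thm-main}, with $\ell-a_I$ in place of $\ell$. The longest blocks of $\psi-\psi_\pi^-=\psi-(\psi^-)^-$ are those of $\psi$. Apply Proposition \ref{prop-res} with $\pi$ and $\sigma$ exchanged.
\end{proof}

Conjecture 3.2 of \cite{JZ} asserts that, if $\psi_\pi$ is generic, no $\sigma$ with a non-generic parameter occurs at the first occurrence index of $\pi$.

\begin{cor}\label{cor-false}
Over every number field, and for every $\ell\ge0$, that conjecture has infinitely many counterexamples with first occurrence index $\ell$.
\end{cor}

\begin{proof}
Let $D$ be a quaternion division algebra with its norm form. Let $W$ be its trace zero subspace, and let $V=D\perp\BH^\ell$. The trivial representation $\sigma$ of the anisotropic group $\SO(W)$ is cuspidal, with parameter $(\one,2)$. By Theorem \ref{thm-main}, it has a non-zero period with infinitely many cuspidal $\pi$ with generic parameters. The Witt index of $V$ is $\ell$, so $\ell$ is their first occurrence index.
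\end{proof}

\section{Branching Problem and Generic Summands}\label{sec-bp}

We keep the letter $\sigma$ for the given representation, which now lives on the larger group.

\begin{thm}[Minimal Summands]\label{thm-br}
Let $\ell\in\{0,1\}$ and $W=W'\perp\BH^\ell$. Let $\sigma$ be cuspidal on $\SO(W)$, with a parameter $\psi$ such that $n(\psi)\ge2\ell+4$. There are an anisotropic vector $w\in W'$ and a cuspidal representation $\pi$ of $\SO(V)(\BA)$, where $V=w^\perp\cap W'$, such that $\sigma$ and $\pi$ have a non-zero Bessel period and $\psi_\pi=\psi^-\boxplus\phi$ with $\phi$ generic.
\end{thm}

\begin{proof}
The hypothesis gives $\dim W-2\ell-1\ge\dim\psi^-+\epsilon+3$. So $a\ge1$ in \eqref{a}, and Proposition \ref{prop-ex}(3) applies. Choose two places $v_1,v_2$ good for $\sigma$, and put $T=\{v_1,v_2\}$ and $k_T=k_{v_1}\times k_{v_2}$. By Proposition \ref{prop-ex}(1),(3) and Lemma \ref{lem-ind}(1), there is a vector $w_T=(w_1,w_2)\in W'(k_T)$ with the following property. Each $w_i$ is anisotropic with split complement, and the module of $(U,\xi_{w_i})$-coinvariants of $\sigma_{v_i}$ has a non-zero part in $\FS_i$.

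Choose a non-zero $\varphi=\otimes\varphi_v\in\sigma$ such that the image of $\varphi_{v_i}$ is non-zero and lies in that part. Let $C$ be a compact open subgroup of the Levi subgroup $(\GL_1^\ell\times\SO(W'))(k_T)$ that fixes $\varphi$. Conjugation by $C$ shows that the property of $\varphi$ persists when $w_T$ is replaced by any element of its orbit $Cw_T$. By weak approximation for $\SO(W)$, a non-zero automorphic form does not vanish identically on $\SO(W)(\BA^T)$.

If $\ell=0$, choose a rational vector $w$ in the open set $k_T^\times Cw_T$. Choose also $g\in\SO(W)(\BA^T)$ with $\varphi(g)\ne0$.

If $\ell=1$, then $U\cong W'$ is abelian, and $Cw_T$ is open in $W'(k_T)$. Take a compact open subgroup $U_0\subset U(k_T)$ so large that $w_T+U_0^\perp\subset Cw_T$. Let $\varphi'$ be the projection of $\varphi$ to the $\xi_{w_T}$-eigenspace of $U_0$. It has the same image as $\varphi$ in the coinvariants, so it is non-zero. Choose $g\in\SO(W)(\BA^T)$ with $\varphi'(g)\ne0$. Fourier expansion along $[U]$ gives
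$$
\varphi'(g)=\sum_{w\in W'(k)\cap(w_T+U_0^\perp)}\CF^{1,w}(\varphi)(g).
$$
Hence $\CF^{1,w}(\varphi)(g)\ne0$ for some rational $w\in Cw_T$.

In both cases put $P(h)=\CF^{\ell,w}(\varphi)(hg)$ for $h\in\SO(V)(\BA)$. This function is non-zero. It is rapidly decreasing because $\varphi$ is cuspidal. It satisfies (i) of Proposition \ref{prop-crit} by the choice of $\varphi$, and (ii) by the definition of the period. That proposition gives $\pi$.
\end{proof}

The Generic Summand Conjecture \cite[Conjecture 5.4]{JZ} concerns a cuspidal representation with a generic parameter. It asserts that some Bessel module at the first occurrence index has a cuspidal summand with a generic parameter.

\begin{cor}[Generic Summand]
Let $\dim W\ge6$. The Generic Summand Conjecture holds for every cuspidal representation of $\SO(W)(\BA)$ with a generic parameter and with first occurrence index at most one. In particular, it holds for $\SO(W)$ whenever $W$ has Witt index at most one.
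\end{cor}

\begin{proof}
Here $\psi^-=0$ and $n(\psi)\ge6$. Apply Theorem \ref{thm-br} with $\ell$ equal to the first occurrence index.
\end{proof}

For $\ell\ge2$ the group $U$ is not abelian, and an automorphic form is not the sum of its Fourier coefficients along characters of $[U]$. The proof of Theorem \ref{thm-br} stops at this point, although Propositions \ref{prop-ex} and \ref{prop-crit} remain valid in every corank.

\end{document}
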